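# Unitary representations and property (T) of unitary groups of von Neumann algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a von Neumann algebra with no finite type I summand. We classify all continuous unitary representations of its unitary group $U(M)$, for both the norm topology and the strong topology, with no separability assumption. We deduce that $U(\ell^2)$ with the norm topology has Kazhdan's property (T), which answers a question of Bekka. We also prove that a II$_1$ factor has property (T) of Connes and Jones if and only if its unitary group has property (T) in the strong topology. For these factors this answers a question of Pestov.

## 1. Introduction

Write $U(M)_u$ and $U(M)_s$ for the unitary group of $M$ with the norm topology and the strong operator topology. A *representation* is a unitary representation with continuous orbit maps, on a Hilbert space of any dimension. Every representation of $U(M)_s$ is thus a representation of $U(M)_u$.

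A topological group has *property (T)* if there are a compact subset $\Omega$ and $\varepsilon>0$ such that $\max_{g\in\Omega}\|\pi(g)\xi-\xi\|\ge\varepsilon$ for every unit vector $\xi$ in every representation $\pi$ without nonzero invariant vectors.

### Previous results

Kirillov [Ki] and Olshanski [Ol] classified the representations of $U(\ell^2)_s$. Pickrell [Pi] showed that $U(\ell^2)_u$ has no further representations on separable spaces. It has many nonseparable irreducible ones, coming for instance from the Calkin algebra; see [Nb].

For other algebras, Beltiţă and Neeb [BN1, BN2] and Nessonov [Nes] studied tensor and polynomial representations. Enomoto and Izumi [EI] classified the characters of $U(M)_s$ for II$_1$ factors $M$, and hence its finite factor representations. Solecki [So] classified the representations of $U(L^\infty(\mu))_s$.

Bekka [Be] proved that $U(\ell^2)_s$ has property (T), and Ibarlucía [Ib] extended this to all Roelcke precompact Polish groups. Pestov [Pe] and Ando and Matsuzawa [AM] showed that various other groups of unitaries do not have property (T). To my knowledge, the following two questions have remained open.

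* Does $U(\ell^2)_u$ have property (T)? ([Be]; see [Pe, §3.3].)
* Is property (T) of $U(M)_s$ related to property (T) of $M$ in the sense of Connes and Jones? ([Pe, §3.6].)

### New results

Let $k,l\ge0$, $d=k+l$ and $S=S_k\times S_l\subset S_d$. A **$(k,l)$-module** over $M$ is a Hilbert space $K$ with the following data:

* unital maps $\alpha_1,\dots,\alpha_d:M\to B(K)$ with mutually commuting ranges, where $\alpha_i$ is a $*$-homomorphism for $i\le k$ and a $*$-antihomomorphism for $i>k$;
* a unitary representation $\sigma$ of $S$ with $\sigma(s)\alpha_i(x)\sigma(s)^*=\alpha_{s(i)}(x)$.

The module is *normal* if all $\alpha_i$ are normal. Morphisms are bounded operators intertwining these data. For a unitary $u$ and a projection $p$ in $M$, put
$$\pi_K(u)=\prod_{i\le k}\alpha_i(u)\prod_{i>k}\alpha_i(u^*),\qquad Z_p=\prod_{i\le k}\alpha_i(p)\prod_{i>k}\alpha_i(1-p).$$
Let $K^S$ be the space of $S$-fixed vectors, and let $K^\circ$ be the closed span of all the spaces $Z_pK^S$. It is a subrepresentation of $\pi_K$. For example, a $(1,1)$-module is an $M$-bimodule, and $K^\circ$ is then the conjugation representation on the orthogonal complement of the central vectors.

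**Theorem A.** *Let $M$ be a von Neumann algebra with no finite type I direct summand.*

1. *Every representation of $U(M)_u$ is equivalent to $\bigoplus_{k,l\ge0}K_{k,l}^\circ$, where $K_{k,l}$ is a $(k,l)$-module.*
2. *For modules $K,L$ of the same type $(k,l)$, restriction is a bijection $\operatorname{Hom}(K,L)\to\operatorname{Hom}_{U(M)}(K^\circ,L^\circ)$. For modules of different types, $K^\circ$ and $L^\circ$ are disjoint. In particular, the modules in (1) are unique up to isomorphism.*
3. *The representation in (1) is continuous on $U(M)_s$ if and only if all $K_{k,l}$ are normal.*

This covers every infinite-dimensional factor. It shows, for instance, that every irreducible representation of $U(M)_u$ is continuous for the operator norm.

**Theorem B.**

1. *If $M$ is properly infinite, then $U(M)_u$ has property (T). In particular, $U(\ell^2)_u$ has property (T).*
2. *If $M$ is a II$_1$ factor, then $U(M)_s$ has property (T) if and only if $M$ has property (T).*

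The "only if" part of B(2) is elementary. The other assertions depend on Theorem A. The Kazhdan sets we obtain are compact, and we do not decide whether finite ones exist.

### Method

We follow the scheme that Neretin [Ner] uses for isometry groups of ultrametric Urysohn spaces, which goes back to Ismagilov and Olshanski. One finds many vectors fixed by large stabilizers and studies the operators that double cosets induce on them. One then passes to an extremal subspace, where only commuting operators and a finite permutation group survive, and rebuilds the representation from that subspace.

Here the stabilizers are unitary groups of corners of $M$. In a finite algebra there is no room to multiply double cosets as in [Ner]. We use instead a double coset that commutes with a complementary corner (Lemma 4.2), and an infinitesimal version of it (Proposition 5.2).

## 2. Notation

From now on $M$ has no finite type I summand, and $G=U(M)$ has the norm topology unless stated otherwise. Inner products are linear in the first variable. A representation is *bounded* if it is continuous for the operator norm on $B(H)$. A *partition* is a finite family of projections with sum $1$.

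For a projection $q$, let $G_q=U(qMq)+(1-q)\subset G$. In a representation $(\pi,H)$, let $H_q$ be the space of $G_q$-fixed vectors and $E_q$ the projection onto it. Recall that $E_q\xi$ is the element of least norm in the closed convex hull of $\pi(G_q)\xi$.

The *state topology* on $G$ is the strong operator topology in the universal representation of the C\*-algebra $M$. A base at $1$ consists of the sets $\{g:\varphi(|g-1|^2)<\delta\}$, where $\delta>0$ and $\varphi$ is a state, not necessarily normal. Each $\pi_K$ is clearly bounded and state-continuous.

We use two consequences of comparison theory [KR, Chapter 6].

**(P1)** For every $n$, $M$ contains a unital system of $n\times n$ matrix units $(e_{ab})$, unique up to unitary conjugacy. Thus $M=M_n\otimes N$, and $N$ has no finite type I summand.

**(P2)** Given $n$ and a projection $p$, the matrix units can be chosen so that $p=\sum_a e_{aa}\otimes p_a$ with commuting projections $p_a\in N$.

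For (P2), we may cut $M$ by finitely many central projections. In type II$_1$, divide each of $p$ and $1-p$ into $n$ equivalent parts, so that $p\in1\otimes N$. In the properly infinite case we may assume $p\sim1$ or $1-p\sim1$, and by symmetry $p\sim1$. Divide $p$ into $n$ projections equivalent to $1$, and add $1-p$ to the first of them.

## 3. Bounded representations

A bounded representation $\pi$ is a homomorphism of Banach–Lie groups. So there is a bounded, complex linear, $*$-preserving Lie homomorphism $\rho:M\to B(H)$ with $\pi(e^{ix})=e^{i\rho(x)}$ for $x=x^*$.

For a partition $(p_a)$, the operators $\rho(p_a)$ commute and have integer spectrum. We call their joint eigenvalues $(m_a)$ *weights*. The *degree* of $\pi$ is the maximum of $\sum_a|m_a|$ over all partitions and weights. Equivalently, it is the largest eigenvalue of any $\rho(2p-1)$ with $p$ a projection. In particular it is finite. Degree zero means that $\pi$ is trivial.

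Fix $d\ge1$ and a decomposition $M=M_d\otimes N$. For $k+l=d$, let $\mu=(1,\dots,1,-1,\dots,-1)$, with $k$ positive and $l$ negative entries. Let $W=W_{k,l}$ be the space of vectors of weight $\mu$ for the partition $(e_{aa})$.

For $\pi_K$ we have $\rho=\sum_i\mu_i\alpha_i$. Thus $\pi_K$ has degree at most $d$, we have $\rho(1)=k-l$, and $Z_p$ is the spectral projection of $\rho(2p-1)$ for the value $d$.

**Lemma 3.1.** *If $\pi$ has degree $d$, then $W_{k,l}\ne0$ for some $k+l=d$.*

*Proof.* Choose $p$ such that $\rho(2p-1)$ has eigenvalue $d$. By (P1) and (P2), we may assume that $p$ is a sum of members of a partition $(e_{aa}\otimes f_j)_{a,j}$. This partition has a weight $(m_{aj})$ with $\sum|m_{aj}|=d$. Choose such a weight with $\sum m_{aj}^2$ minimal, and a unit vector $\xi$ of this weight.

Suppose $m_{aj}\ge2$. Then fewer than $d$ entries are nonzero, so $m_{bj}=0$ for some $b$. For $x=e_{ba}\otimes f_j$,
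$$\|\rho(x)\xi\|^2-\|\rho(x^*)\xi\|^2=m_{aj}-m_{bj}>0.$$
So $\rho(x)\xi$ is a nonzero weight vector, with the entries $m_{aj},0$ replaced by $m_{aj}-1,1$. This contradicts minimality. The case $m_{aj}\le-2$ is symmetric.

There are therefore exactly $d$ nonzero entries, each equal to $\pm1$. Permutation matrices in the algebras $M_d\otimes f_j$ permute the index $a$ independently for each $j$. We can thus give the nonzero entries distinct indices $a$, with the positive entries first. ∎

**Lemma 3.2.** *If $\pi$ has degree at most $d$, then $W$ is a $(k,l)$-module over $N$, with*
$$\gamma_a(y)=\mu_a\,\rho(e_{aa}\otimes y)|_W,\qquad \sigma_W(s)=\pi\Big(\sum_a e_{s(a)a}\Big)\Big|_W.$$
*If $\pi$ is continuous on $U(M)_s$, this module is normal.*

*Proof.* For a projection $f\in N$, split $e_{aa}$ into $e_{aa}\otimes f$ and $e_{aa}\otimes(1-f)$. On $W$, the corresponding entries $m',m''$ of a weight satisfy $m'+m''=\mu_a$ and $|m'|+|m''|\le1$. So $\gamma_a(f)$ is a projection.

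A bounded linear map that preserves projections preserves their orthogonality. By the spectral theorem it is a Jordan homomorphism. Since also $\gamma_a([x,y])=\mu_a[\gamma_a(x),\gamma_a(y)]$, the map $\gamma_a$ is a homomorphism for $a\le k$ and an antihomomorphism for $a>k$. Commutation and covariance are immediate.

By exponentiation, for unitaries $y_a\in N$,
$$\pi\Big(\sum_a e_{aa}\otimes y_a\Big)\Big|_W=\prod_{a\le k}\gamma_a(y_a)\prod_{a>k}\gamma_a(y_a^*).\tag{1}$$
If $\pi$ is continuous on $U(M)_s$, apply (1) with $y_a=1-2f$ and the other entries equal to $1$. It shows that $\gamma_a$ preserves suprema of increasing nets of projections, so $\gamma_a$ is normal. ∎

**Lemma 3.3.** *If $\pi$ has degree at most $d$ and $P_W$ is the projection onto $W$, then for all $u=\sum e_{ab}\otimes u_{ab}\in G$,*
$$P_W\pi(u)|_W=\sum_{s\in S}\sigma_W(s)\prod_{a\le k}\gamma_a(u_{s(a)a})\prod_{a>k}\gamma_a\big((u_{s(a)a})^*\big).\tag{2}$$

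*Proof.* Put $p=\sum_{a\le k}e_{aa}$ and $r=1-p$. Let $V\supset W$ be the eigenspace of $\rho(p-r)$ for the value $d$. On $A=pMp\oplus(rMr)^{\rm op}$ define the Lie homomorphism $\lambda(x,y)=(\rho(x)-\rho(y))|_V$. By the degree bound, for any partition $(f_j)$ in $A$, the joint eigenvalues $m_j$ of the $\lambda(f_j)$ are nonnegative integers with sum $d$.

*Step 1: a polynomial.* The map $F(z)=\exp\lambda(\log z)$ is holomorphic near $1\in A$. For $z=\sum t_jf_j$ it acts on each joint eigenspace by $\prod t_j^{m_j}$. Hence its Taylor terms at $1$ of degree greater than $d$ vanish on self-adjoint elements with finite spectrum. By density and complexification they vanish identically. So $F$ extends to a continuous polynomial on $A$. Moreover, $F(x,y^*)=\pi(x+y)|_V$ for unitaries $x\in pMp$ and $y\in rMr$ with finite spectrum, and hence for all unitaries.

*Step 2: compression to $V$.* Let $u\in G$ be close to $1$, with blocks $x=pup$, $b=pur$, $c=rup$, $y=rur$. The inverse of the Schur complement $y-cx^{-1}b$ is $ru^{-1}r=y^*$. Taking inverses and logarithms in the corners, we get
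$$u=\exp(cx^{-1})\,\exp(\log x-\log y^*)\,\exp(x^{-1}b).$$
By the Baker–Campbell–Hausdorff formula, $e^z\mapsto e^{\rho(z)}$ is a local homomorphism. The operators in $\rho(pMr)$ raise the eigenvalue of $\rho(p-r)$ by $2$, so they kill $V$. Taking adjoints gives $P_V\rho(rMp)=0$. Therefore
$$P_V\pi(u)|_V=F\big(pup,(rur)^*\big).$$
Both sides are real analytic along one-parameter groups, and these cover $G$. So the identity holds for all $u\in G$.

*Step 3: compression to $W$.* For $z=x+y\in pMp+rMr$, put $\Phi(z)=P_WF(x,y^*)|_W$. For diagonal unitaries $t,t'\in M_d$,
$$\Phi(tzt')=\prod_a(t_at'_a)^{\mu_a}\,\Phi(z).$$
Indeed, this holds for unitary $z$, and a polynomial on $A$ that vanishes on $U(A)$ is zero.

Expand $\Phi$ into terms homogeneous in each entry $z_{ab}$ with $a,b\le k$ and each $(z_{ab})^*$ with $a,b>k$. The last identity forces every term to have total degree one in each row and each column. So $\Phi=\sum_{s\in S}\Phi_s$, where $\Phi_s$ is multilinear in the $z_{s(a)a}$ for $a\le k$ and the $(z_{s(a)a})^*$ for $a>k$.

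Evaluate on the unitaries $\sum_a e_{s(a)a}\otimes y_a$ and use (1). Since unitaries span $N$, this identifies $\Phi_s$ with the corresponding term of (2). ∎

**Proposition 3.4.** *Parts (2) and (3) of Theorem A hold, and part (1) holds for bounded representations. In particular, bounded representations are state-continuous.*

*Proof.* A $(k,l)$-module $K$ over $M_d\otimes N$ carries $d$ commuting unital representations of $M_d$, where we use transposition for $i>k$. So
$$K=(\mathbb C^d)^{\otimes d}\otimes K_0,$$
where $K_0$ is a $(k,l)$-module over $N$, and $S$ acts both on $K_0$ and by permuting the tensor factors. The correspondence $K\leftrightarrow K_0$ is an equivalence of categories that preserves normality.

Let $\epsilon=\epsilon_1\otimes\dots\otimes\epsilon_d$, where $(\epsilon_a)$ is the standard basis of $\mathbb C^d$. The basis tensors of weight $\mu$ are exactly the $S$-translates of $\epsilon$. Hence
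$$w\mapsto|S|^{-1/2}\sum_{s\in S}\sigma(s)(\epsilon\otimes w)$$
is a unitary from $K_0$ onto the space $W$ of the representation $K^S$. It is an isomorphism of modules. Indeed, $\rho(e_{aa}\otimes y)$ acts on $\epsilon\otimes w$ through the $a$-th factor only, and $\pi_K(\sum_a e_{s(a)a})$ sends $\epsilon\otimes w$ to $\sigma(s)^{-1}(\epsilon\otimes sw)$.

In any representation of degree at most $d$, let $[W_{k,l}]$ be the subrepresentation generated by $W_{k,l}$. On it $\rho(1)=k-l$, so these subspaces are mutually orthogonal for $k+l=d$. By Lemma 3.1, the orthogonal complement of their sum has degree less than $d$.

In $K^S$ only the pair $(k,l)$ can occur, and every $Z_p$ kills this complement. Also $W\subset Z_pK^S$ for $p=\sum_{a\le k}e_{aa}$. Thus $K^\circ=[W]$.

By (2), a unitary module isomorphism $T:W\to W'$ extends to an equivalence $[W]\to[W']$, by $\pi(g)w\mapsto\pi'(g)Tw$. So each $[W_{k,l}]$ is equivalent to $K^\circ$ with $K_0=W_{k,l}$. Induction on the degree proves (1) for bounded representations.

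Restriction $\operatorname{End}_G(K^\circ)\to\operatorname{End}(W)$ is injective because $W$ is cyclic. Its range contains all unitaries, so it is bijective. Since $\operatorname{End}(K)\to\operatorname{End}(W)$ is also bijective, so is $\operatorname{End}(K)\to\operatorname{End}_G(K^\circ)$. Applying this to $K\oplus L$ gives the first assertion of (2).

Every nonzero subrepresentation of $K^\circ$ contains a nonzero vector of $W$. It therefore has degree $k+l$, and $\rho(1)=k-l$ on it. This gives disjointness.

Finally, if $K$ is normal, then $\pi_K$ is continuous on $U(M)_s$. Conversely, if $K^\circ$ is continuous on $U(M)_s$, then $K_0\cong W$ is normal by Lemma 3.2, so $K$ is normal. ∎

## 4. Fixed vectors and double cosets

Now let $\pi$ be an arbitrary representation of $G$. The first lemma is a variant of an argument of Olshanski and Pickrell; compare [Nb, §1].

**Lemma 4.1.** *For every unit vector $\xi$ and $\varepsilon>0$ there is $n$ such that, among any $n$ orthogonal projections, some $q$ satisfies $\|E_q\xi-\xi\|\le3\varepsilon$.*

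*Proof.* Choose an integer $m$ such that $\|g-1\|\le4/m$ implies $\|\pi(g)\xi-\xi\|\le\varepsilon$. Take $n\ge m^2/\varepsilon^2$.

Let $q_1,\dots,q_n$ be orthogonal projections and let $u_a\in G_{q_a}$ be arbitrary. Write $u_a=v_a^m$ with $v_a\in G_{q_a}$ and $\|v_a-1\|\le4/m$. The operators $t_a=(2-\pi(v_a)-\pi(v_a)^*)/4$ are commuting positive contractions. Put $\eta=\prod_a(1-t_a)\xi$.

This is a convex combination of vectors $\pi(g)\xi$ with $\|g-1\|\le4/m$, so $\|\eta-\xi\|\le\varepsilon$. By the spectral theorem,
$$\sum_a\|\pi(v_a)\eta-\eta\|^2=4\Big\langle\sum_at_a\prod_b(1-t_b)^2\xi,\xi\Big\rangle\le\sup_{s\ge0}4se^{-2s}<1.$$
So $\|\pi(u_a)\xi-\xi\|\le2\varepsilon+m/\sqrt n\le3\varepsilon$ for some $a$.

As the $u_a$ were arbitrary, there is one index $a$ for which every element of $G_{q_a}$ moves $\xi$ by at most $3\varepsilon$. Now take the closed convex hull of the orbit. ∎

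**Lemma 4.2.** *Let $p,q$ be orthogonal projections with $p\precsim q$. Then $H_q$ is the closed span of bounded subrepresentations of $G_p$.*

*Proof.* Choose $v$ with $v^*v=p$ and $vv^*\le q$. For $0<\theta<1/2$, put $r=\exp\theta(v-v^*)$ and consider the double coset operator
$$C_\theta=E_q\pi(r)|_{H_q}.$$
It is self-adjoint, because $1-2q\in G_q$ conjugates $r$ to $r^{-1}$. It also commutes with $G_p$. Indeed, for $u\in U(pMp)$, the unitary $u+vuv^*+(1-p-vv^*)$ commutes with $r$ and acts on $H_q$ as $u+1-p$ does.

So the spectral subspace $V_\theta$ of $C_\theta$ for $[7/8,1]$ is $G_p$-invariant. As $\theta\to0$ we have $C_\theta\to1$ strongly, so these subspaces span a dense subspace of $H_q$. It remains to show that $G_p$ is bounded on $V_\theta$.

Let $f\le p$ be a nonzero projection. The space $V_\theta$ is spanned by unit vectors $\zeta$ with $\pi(e^{itf})\zeta=e^{imt}\zeta$ for some $m\in\mathbb Z$. We will bound $|m|$ independently of $f$.

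The matrix units $f,\ fv^*,\ vf,\ vfv^*$ determine a copy of $U(2)$ in $G$, in which $\operatorname{diag}(a,b)$ acts on $\zeta$ by $a^m$. Every $g\in U(2)$ has the form
$$g=\operatorname{diag}(e^{i\arg g_{11}},b)\,R\,\operatorname{diag}(1,b')$$
with $R$ a real rotation. Since $\operatorname{diag}(1,-1)$ conjugates $R$ to $R^{-1}$,
$$\langle\pi(g)\zeta,\zeta\rangle\in e^{im\arg g_{11}}\,\mathbb R.\tag{3}$$

For $|z|=1$, let $h_z=1+(z-1)vfv^*\in G_q$ and $g_z=rh_zr^{-1}$. Then $g_z$ lies in this copy of $U(2)$, and $(g_z)_{11}=\cos^2\theta+z\sin^2\theta$. Also
$$\|\pi(g_z)\zeta-\zeta\|\le2\|\pi(r)\zeta-\zeta\|\le1.$$
So the matrix coefficient of $g_z$ has positive real part. By (3), $\cos(m\arg(g_z)_{11})\ne0$ for all $z$. These arguments fill an interval $[-\kappa,\kappa]$, where $\kappa>0$ depends only on $\theta$. Hence $|m|\le c:=2/\kappa$.

Thus $\|(\pi(e^{itf})-1)|_{V_\theta}\|\le c|t|$ for all projections $f\le p$. A positive $x\in pMp$ with finite spectrum is a sum $\sum t_jf_j$ with commuting projections $f_j$, with $t_j\ge0$ and $\sum t_j=\|x\|$. By approximation, and by splitting into positive and negative parts, we get $\|(\pi(e^{ix})-1)|_{V_\theta}\|\le2c\|x\|$ for all self-adjoint $x\in pMp$. ∎

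**Lemma 4.3.** *Let $f_1,\dots,f_n$, $n\ge2$, be orthogonal projections with sum $p$. A representation of $G_p$ that is state-continuous on each $G_{f_a+f_b}$, $a\ne b$, is state-continuous.*

*Proof.* Let $g_i\to1$ be a net in $G_p$ with the state topology. Write $g_i=\exp(\sqrt{-1}\,x_i)$ with $x_i\in pMp$ self-adjoint, $\|x_i\|\le4$ and $x_i^2\le3|g_i-1|^2$.

Let $\mathcal A$ be the C\*-algebra of bounded nets in $pMp$, on the same index set, that tend to $0$ $*$-strongly in the universal representation. Then $x=(x_i)\in\mathcal A_{sa}$. The space $\mathcal A_{sa}$ is the direct sum of the closed subspaces
$$\mathcal A_{ab}=\{f_ayf_b+f_byf_a:y\in\mathcal A_{sa}\},\qquad a\le b.$$
The map $(y_{ab})\mapsto-\sqrt{-1}\,\log\prod_{a\le b}\exp(\sqrt{-1}\,y_{ab})$ is analytic near $0$, with derivative the identity. By the inverse function theorem, its range contains $x/m$ for some integer $m$. Hence
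$$g_i=\Big(\prod_{a\le b}\exp(\sqrt{-1}\,y_{ab,i})\Big)^m.$$
This is a fixed finite product of nets, each tending to $1$ inside one of the given subgroups. So $\pi(g_i)\to1$ strongly. ∎

**Proposition 4.4.** *Every representation of $G$ is state-continuous.*

*Proof.* Write $1=p_1+p_2+p_3$ with equivalent projections. Given $\xi$ and $\varepsilon$, take $n$ from Lemma 4.1 and divide each $p_j$ into $2n$ equivalent parts. Group the parts of $p_3$ into $n$ pairs. The sum $q$ of some pair satisfies $\|E_q\xi-\xi\|\le3\varepsilon$.

Let $f_1,\dots,f_{4n}$ be the parts of $p_1+p_2$. For $a\ne b$ we have $f_a+f_b\sim q$, and the corresponding corner has no finite type I summand. By Lemma 4.2 and Proposition 3.4, $G_{f_a+f_b}$ is state-continuous on $H_q$. By Lemma 4.3, so is $G_{p_1+p_2}$.

Since $\xi$ and $\varepsilon$ were arbitrary, $G_{p_1+p_2}$ is state-continuous on $H$. The same holds for $G_{p_1+p_3}$ and $G_{p_2+p_3}$. Apply Lemma 4.3 once more. ∎

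## 5. Decomposition into bounded representations

Consider an element $L=\sum_jc_j(2-g_j-g_j^{-1})$ of the convolution algebra $\ell^1(G)$, with $c_j\ge0$ and $\sum c_j<\infty$. Then $\nu=e^{-L}$ is a probability measure with countable support. For any unitary representation $\lambda$ and any vector $\zeta$,
$$\langle\lambda(L)\zeta,\zeta\rangle=\sum_jc_j\|\lambda(g_j)\zeta-\zeta\|^2.$$
Since $1-e^{-s}\le s$, it follows that
$$\int\|\lambda(g)\zeta-\zeta\|^2\,d\nu(g)=2\big\langle(1-e^{-\lambda(L)})\zeta,\zeta\big\rangle\le2\sum_jc_j\|\lambda(g_j)\zeta-\zeta\|^2.\tag{4}$$
The next lemma combines (4) with duality, in the spirit of Ball's extension theorem [Ba].

**Lemma 5.1.** *In every nonzero representation there is a unit vector $\eta$ such that, for some positive functional $\varphi$ on $M$,*
$$\|\pi(g)\eta-\eta\|^2\le\varphi(|g-1|^2)\qquad(g\in G).\tag{5}$$

*Proof.* Fix a unit vector $\xi$. By Proposition 4.4, a sufficiently large multiple $\varphi$ of a suitable state satisfies
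$$\|\pi(g)\xi-\xi\|^2\le\tfrac14+\psi(g)\quad(g\in G),\qquad\text{where }\psi(g)=\varphi(|g-1|^2).$$
Let $\mathcal C=\{\eta:\|\eta\|\le1,\ \operatorname{Re}\langle\eta,\xi\rangle\ge1/2\}$. This set is convex and weakly compact. Fix $g_1,\dots,g_r\in G$ and $\varepsilon>0$, and define the convex functions
$$f_j(\eta)=\frac{\|\pi(g_j)\eta-\eta\|^2}{\psi(g_j)+\varepsilon}.$$

Given a probability vector $(t_j)$, form $L$ and $\nu$ with $c_j=t_j/(4\psi(g_j)+4\varepsilon)$, and put $\eta=e^{-\pi(L)}\xi$. Applying (4) to the GNS representation of $\varphi$ gives $\int\psi\,d\nu\le1/2$. Hence
$$2-2\langle\eta,\xi\rangle=\int\|\pi(g)\xi-\xi\|^2\,d\nu(g)\le\tfrac34,$$
so $\eta\in\mathcal C$. Moreover,
$$\sum_jt_jf_j(\eta)=4\langle\pi(L)e^{-2\pi(L)}\xi,\xi\rangle<1.$$

Consider the convex set of all $y\in\mathbb R^r$ such that $y\ge(f_j(\eta))_j$ coordinatewise for some $\eta\in\mathcal C$. If it missed $(-\infty,1)^r$, separation would give a probability vector $t$ with $\sum t_jf_j\ge1$ on $\mathcal C$. We have just excluded this. So some $\eta\in\mathcal C$ has $f_j(\eta)<1$ for all $j$.

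The weakly closed sets $\{\eta\in\mathcal C:\|\pi(g)\eta-\eta\|^2\le\psi(g)+\varepsilon\}$, for $g\in G$ and $\varepsilon>0$, thus have the finite intersection property. A common point is nonzero and satisfies (5). Normalize it and rescale $\varphi$. ∎

**Proposition 5.2.** *Every nonzero representation has a nonzero bounded subrepresentation.*

*Proof.* Fix $\eta$ and $\varphi$ as in Lemma 5.1.

*Step 1: derivatives.* Let $\mathcal D$ be the space of vectors $\zeta$ for which there is $C$ with $\|\pi(g)\zeta-\zeta\|\le C\|g-1\|$ for all $g$. It contains $\eta$. For fixed $C$ this condition defines a closed, convex, $G$-invariant set. So $\mathcal D$ is invariant under $G$ and under every $E_q$.

For $x=x^*$, let $\rho(x)$ be the self-adjoint generator of $t\mapsto\pi(e^{itx})$. By the spectral theorem its domain contains $\mathcal D$, and $\|\rho(x)\zeta\|\le C\|x\|$. Since $e^{it(x+y)}=e^{itx}e^{ity}r_t$ with $\|r_t-1\|=O(t^2)$, the map $x\mapsto\rho(x)\zeta$ is real linear. Extend it complex linearly to $M$. For $\zeta,\zeta'\in\mathcal D$,
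$$\rho(gxg^*)\pi(g)\zeta=\pi(g)\rho(x)\zeta,\qquad\langle\rho(x)\zeta,\zeta'\rangle=\langle\zeta,\rho(x^*)\zeta'\rangle.$$
For self-adjoint $x,y$ these identities give
$$\langle\rho(y)\zeta,\pi(e^{-itx})\zeta\rangle=\langle\pi(e^{itx})\zeta,\rho(e^{itx}ye^{-itx})\zeta\rangle.$$
Differentiating at $t=0$ yields $\langle\rho([x,y])\zeta,\zeta\rangle=\langle\rho(y)\zeta,\rho(x)\zeta\rangle-\langle\rho(x)\zeta,\rho(y)\zeta\rangle$. With $v=x+iy$, this reads
$$\|\rho(v)\zeta\|^2-\|\rho(v^*)\zeta\|^2=\langle\rho(v^*v-vv^*)\zeta,\zeta\rangle.\tag{6}$$

*Step 2: an invariant form.* Take unital matrix units $(e_{ab})_{0\le a,b\le n}$. Put $q=e_{00}$ and $\mathcal D_q=\mathcal D\cap H_q$. Call a finite family $(v_a)$ in $qM(1-q)$ a *frame* if $\sum v_a^*v_a=1-q$. An example is $(e_{0a})_{a\ge1}$.

For $\zeta\in\mathcal D_q$, define a sesquilinear form on $qM(1-q)$ by
$$B(v,w)=\langle\rho(v)\zeta,\rho(w)\zeta\rangle+\langle\rho(w^*)\zeta,\rho(v^*)\zeta\rangle.$$
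As $\zeta$ is $G_q$-fixed, $B(uv,uw)=B(v,w)$ for $u\in U(qMq)$. By linearity, $B(cv,w)=B(v,c^*w)$ for all $c\in qMq$. For two frames we get
$$\sum_jB(w_j,w_j)=\sum_{a,j}B(w_jv_a^*v_a,w_j)=\sum_{a,j}B(v_a,v_aw_j^*w_j)=\sum_aB(v_a,v_a).$$
So the quadratic form
$$Q(\zeta)=\sum_a\big(\|\rho(v_a)\zeta\|^2+\|\rho(v_a^*)\zeta\|^2\big)$$
on $\mathcal D_q$ does not depend on the frame. Conjugation by $G_{1-q}$ takes frames to frames, so $Q$ is $G_{1-q}$-invariant.

Let $x\in(1-q)M(1-q)$ be a self-adjoint contraction, and put $x_\pm=(1-q\pm x)/2$. The elements $w_{a,\pm}=v_ax_\pm^{1/2}$ together form a frame, and
$$x=\sum_a(w_{a,+}^*w_{a,+}-w_{a,-}^*w_{a,-}).$$
Since $\rho(qMq)\zeta=0$, equation (6) gives
$$|\langle\rho(x)\zeta,\zeta\rangle|\le Q(\zeta).\tag{7}$$

*Step 3: an intertwiner.* Complete $\mathcal D_q$ in the Hilbert norm $(\|\zeta\|^2+Q(\zeta))^{1/2}$. The group $G_{1-q}$ acts unitarily on the completion, and the inclusion of $\mathcal D_q$ extends to an equivariant contraction $J$ into $H$. So $T_q=JJ^*$ is a positive contraction commuting with $\pi(G_{1-q})$.

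Let $x\in(1-q)M(1-q)$ be self-adjoint. By (7), the Hermitian form $\langle\rho(x)\zeta,\zeta'\rangle$ has norm at most $\|x\|$ on the completion. Integrating along $t\mapsto\pi(e^{itx})\zeta$ gives $\|J^*(\pi(e^{ix})-1)J\|\le\|x\|$. Therefore
$$\|(\pi(e^{ix})-1)T_q^2\|\le\|x\|.\tag{8}$$

*Step 4: a lower bound.* Let $y=ze_{0a}+\bar ze_{a0}$ with $|z|=1$ and $a\ge1$. For $h\in G_q$ we have $(h^*yh)^2=q+e_{aa}$. By (5), every vector $\zeta=\pi(h)\eta$ satisfies
$$\|\pi(e^{ity})\zeta-\zeta\|^2\le t^2\varphi(q+e_{aa}).$$
By convexity so does $E_q\eta$. Hence $\|\rho(y)E_q\eta\|^2\le\varphi(q+e_{aa})$. Averaging over $z=1,i$ and summing over $a$ gives
$$Q(E_q\eta)\le\varphi(1)+n\varphi(q).$$
Pairing $J^*\eta$ with $E_q\eta$ in the completion, we obtain
$$\langle T_q\eta,\eta\rangle=\|J^*\eta\|^2\ge\frac{\|E_q\eta\|^4}{1+\varphi(1)+n\varphi(q)}.\tag{9}$$
Also $\|E_q\eta-\eta\|^2\le4\varphi(q)$, again by (5).

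*Step 5: the limit $q\to0$.* Given $n$ and a state $\omega$, relabel the matrix units so that
$$(\varphi+\omega)(q)\le\frac{\varphi(1)+1}{n+1}.$$
Take for $\omega$ the average of any finite set of states, and take $n$ large. This produces a net of such projections $q$ that tends strongly to $0$ in the universal representation and satisfies $n\varphi(q)\le\varphi(1)+1$.

Pass to a subnet along which $T_q^2$ converges weakly to an operator $F\ge0$. Since $\langle T_q^2\eta,\eta\rangle\ge\langle T_q\eta,\eta\rangle^2$, inequality (9) shows that $F\ne0$.

For self-adjoint $x\in M$, the unitaries $g_q=\exp(i(1-q)x(1-q))\in G_{1-q}$ converge to $e^{ix}$ in the state topology. By Proposition 4.4, $\pi(g_q)\to\pi(e^{ix})$ $*$-strongly. We may therefore pass to weak limits in the relation $\pi(g_q)T_q^2=T_q^2\pi(g_q)$ and in (8). We find that $F$ commutes with $\pi(G)$ and that
$$\|(\pi(e^{ix})-1)F\|\le\|x\|.$$
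For small $\varepsilon>0$, the spectral subspace of $F$ for $[\varepsilon,1]$ is thus a nonzero bounded subrepresentation. ∎

**Proof of Theorem A.** By Proposition 5.2 and Zorn's lemma, every representation is a direct sum of bounded ones. Apply Proposition 3.4 and collect the modules of each type, using $(\bigoplus K_j)^\circ=\bigoplus K_j^\circ$. ∎

## 6. Property (T)

We need a spectral gap that is uniform in the degree. The following lemma allows us to treat one dyadic range of degrees at a time.

**Lemma 6.1.** *Give $G$ the metric $\delta(g,h)=\|g-h\|$, or $\delta(g,h)=\|g-h\|_2$ if $M$ is a II$_1$ factor. Suppose that there is a constant $C$ and, for each $D\in\{1,2,4,\dots\}$, a separably supported Borel probability measure $\nu_D$ such that:*

* *$\int\delta(g,1)\,d\nu_D(g)\le CD^{-1/2}$;*
* *$\|\pi_K(\nu_D)|_{K^\circ}\|\le3/4$ whenever $K^\circ$ is $\delta$-continuous and $D\le k+l<2D$.*

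*Then $(G,\delta)$ has property (T).*

*Proof.* Let $g_0,g_1,\dots$ be independent, with $g_j$ of law $\nu_{2^j}$. The metric is complete and bi-invariant, and $\sum_j\delta(g_j,1)<\infty$ almost surely. So the product $g_0g_1g_2\cdots$ converges almost surely. Its law $\nu$ lives on a complete separable subgroup, so there is a compact set $\Omega$ with $\nu(\Omega)\ge15/16$.

In any representation, $\pi(\nu)$ is the strong limit of the products $\pi(\nu_1)\pi(\nu_2)\cdots\pi(\nu_{2^j})$ of contractions. Its norm is therefore at most $3/4$ on every $\delta$-continuous $K^\circ$ with $k+l\ge1$. By Theorem A, the same bound holds in every representation without nonzero invariant vectors.

For a unit vector $\xi$ in such a representation, $\int\|\pi(g)\xi-\xi\|^2d\nu(g)\ge1/2$. The complement of $\Omega$ contributes at most $1/4$. Hence $\max_{g\in\Omega}\|\pi(g)\xi-\xi\|\ge1/2$. ∎

### Proof of Theorem B(1)

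Fix $D$, and put $n=100D^2$ and $\theta=D^{-1/2}$. Choose a partition $f_1,\dots,f_n$ with every $f_s\sim1$. For each $s$, choose a unital copy $B_s\subset M$ of $M_n$ whose matrix units satisfy $e^s_{11}=1-f_s$. This is possible because $1-f_s\sim1$, and $f_s$ splits into $n-1$ projections equivalent to $1$.

Choose $s$ uniformly, then $w\in U(B_s)$ according to Haar measure, and then independent uniform signs $\varepsilon_1,\dots,\varepsilon_n$. Put $p_a=we^s_{aa}w^*$. Let $\nu_D$ be the law of
$$g=\sum_ae^{i\theta\varepsilon_a}p_a.$$
It has compact support, and $\|g-1\|\le D^{-1/2}$.

Let $K$ be a module with $D\le d<2D$. On the range of $\prod_i\alpha_i(p_{a_i})$, the average of $\pi_K(g)$ over the signs is a real scalar of modulus at most $1$. It equals $\cos^d\theta$ when the $a_i$ are distinct. Hence
$$\pm\pi_K(\nu_D)\le\cos^d\theta+\sum_{i<j}\mathbb E\,\Delta_{ij},\qquad\text{where }\Delta_{ij}=\sum_a\alpha_i(p_a)\alpha_j(p_a).\tag{10}$$

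For a Haar distributed rank-one projection $p$ in $M_n$, we have $\mathbb E(p\otimes p)=(1+\sum e_{ab}\otimes e_{ba})/(n(n+1))$. So for fixed $s$,
$$\mathbb E_w\Delta_{ij}=\frac{1+X_s}{n+1},\qquad\text{where }X_s=\sum_{a,b}\alpha_i(e^s_{ab})\alpha_j(e^s_{ba}).$$
If $\mu_i=\mu_j$, then $X_s$ is a self-adjoint unitary, so $\mathbb E\Delta_{ij}\le2/n$.

If $\mu_i\ne\mu_j$, multiplying matrix units shows that $P_s=X_s/n$ is a projection and that $P_s\alpha_i(e^s_{11})P_s=P_s/n$. Thus $\|P_s\alpha_i(1-f_s)\|^2\le1/n$, and
$$\|P_s\xi\|^2\le2\|\alpha_i(f_s)\xi\|^2+\tfrac2n\|\xi\|^2.$$
The $f_s$ are orthogonal, so averaging over $s$ gives $\mathbb EP_s\le4/n$. Hence $\mathbb E\Delta_{ij}\le5/n$.

Since $\cos\theta\le e^{-\theta^2/2}$ on $[0,1]$, inequality (10) now gives
$$\|\pi_K(\nu_D)\|\le e^{-1/2}+2D^2\cdot\frac5n=e^{-1/2}+\frac1{10}<\frac34.$$
Lemma 6.1 applies. ∎

### Proof of Theorem B(2)

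Let $M$ be a II$_1$ factor with trace $\tau$. The strong topology on $G$ is given by $\|\cdot\|_2$.

Recall that $M$ has property (T) if there are a finite set $\mathcal F\subset M$ and $\delta>0$ with the following property: every normal bimodule containing a unit vector $\xi$ with $\|x\xi-\xi x\|\le\delta$ for all $x\in\mathcal F$ has a nonzero central vector. By [CJ, Proposition 1], there are then unitaries $u_1,\dots,u_m$ and $c>0$ such that, in every normal bimodule,
$$\sum_j\|u_j\xi-\xi u_j\|^2\ge c\,\|\xi-P\xi\|^2.\tag{11}$$
Here $P$ is the projection onto the central vectors.

**Suppose that $M$ has property (T).** Fix $D$ and put $n=4D$. Let $v$ be a random unitary with law $\exp(-t\sum_j(2-u_j-u_j^{-1}))$. By (11), for $t$ large enough, the conjugation representation $\Theta$ on every normal bimodule satisfies
$$\|\mathbb E\,\Theta(v)-P\|\le1/n.$$
Let $w,w'$ be uniform on the $n^2$ clock-and-shift unitaries in a unital copy of $M_n$ in $M$, with $w,v,w'$ independent. These unitaries form an orthonormal basis of $M_n$, so
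$$\mathbb E(w^*\otimes w)=\frac1n\sum_{a,b}e_{ab}\otimes e_{ba},$$
which has norm $1/n$. Put $u=wvw'$.

Let $K$ be a normal module with $D\le d<2D$, and let $\xi\in K^\circ$ be a unit vector. We have
$$\rho(u)^*\rho(u)=d+\sum_{i\ne j}\mu_i\mu_j\,\alpha_i(u^*)\alpha_j(u).$$
We claim that $|\mathbb E\langle\alpha_i(u^*)\alpha_j(u)\xi,\xi\rangle|\le1/n$ for $i\ne j$. There are three cases.

* If $i,j\le k$, the operator is $\alpha_i(vw')^*\,\alpha_i(w^*)\alpha_j(w)\,\alpha_j(vw')$. Average over $w$.
* If $i,j>k$, it is $\alpha_i(wv)^*\,\alpha_i(w'^*)\alpha_j(w')\,\alpha_j(wv)$. Average over $w'$.
* Otherwise it is $\Theta(u)$ or $\Theta(u)^*$, for the bimodule given by $\alpha_i$ and $\alpha_j$. Since $\Theta(g)P=P\Theta(g)=P$ for all $g$, we have $\|\mathbb E\Theta(u)-P\|\le1/n$. Every $Z_p$ kills the central vectors, so $P\xi=0$.

It follows that
$$\mathbb E\|\rho(u)\xi\|^2\ge d-d^2/n\ge D/2.$$
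Let $x$ be $\operatorname{Re}u$ or $\operatorname{Im}u$, each with probability $1/2$. Then $\|x\|\le1$ and $\mathbb E\|\rho(x)\xi\|^2\ge D/8$.

Put $g=\exp(ix/(2D))$. We have $\|\rho(x)\|\le2D$, and $|e^{it}-1|^2\ge t^2/2$ for $|t|\le1$. Therefore
$$\mathbb E\|\pi_K(g)\xi-\xi\|^2\ge\frac1{64D}.$$
Let $L=64D\;\mathbb E(2-g-g^{-1})\in\ell^1(G)$ and $\nu_D=e^{-L}$. Then $\pi_K(L)\ge1$ on $K^\circ$, so $\|\pi_K(\nu_D)|_{K^\circ}\|\le e^{-1}$. Applying (4) to the vector $1\in L^2(M)$ gives
$$\int\|h-1\|_2^2\,d\nu_D(h)\le2\cdot64D\cdot\frac1{4D^2}=\frac{32}D.$$
By Theorem A(3) and Lemma 6.1, $U(M)_s$ has property (T).

**Suppose that $M$ does not have property (T).** There is then a net of normal bimodules without nonzero central vectors, and of unit vectors $\xi_i$ in them, with $\|x\xi_i-\xi_ix\|\to0$ for all $x\in M$.

Every weak\* cluster point of the left or right vector states of the $\xi_i$ is a tracial state, hence equals $\tau$. So these states converge weakly to $\tau$ in $M_*$. Convex combinations of them are realized by vectors $\bigoplus t_i^{1/2}\xi_i$.

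Let $\Omega\subset U(M)_s$ be compact, let $\delta>0$, and let $\mathcal F\subset\Omega$ be a finite $\delta$-net for $\|\cdot\|_2$. Apply Mazur's theorem in $M_*\oplus M_*$ to a tail of the net. We obtain a unit vector $\xi$, in a normal bimodule without nonzero central vectors, such that $\|x\xi-\xi x\|\le\delta$ for $x\in\mathcal F$ and both vector states are within $\delta$ of $\tau$ in norm. Then
$$\|g\xi g^*-\xi\|\le\delta+2(\delta^2+4\delta)^{1/2}\qquad(g\in\Omega).$$
The conjugation representation has no nonzero invariant vectors. As $\Omega$ and $\delta$ were arbitrary, $U(M)_s$ does not have property (T). ∎
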